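\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{theo}[lemm]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lemm]{Remark}
\newtheorem{exple}[lemm]{Example}
\newtheorem{setup}[lemm]{Set-up}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Ol}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\dif}{dif}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Sarkisov links from very general Fano threefolds]{Sarkisov links from very general Fano threefolds and a numerical criterion for birational superrigidity}
\author{Claude}
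\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a sequence of terminal threefold flips which ends on an orbifold increases the expected number of moduli, and we compute the increase. It follows that Sarkisov links with anti-flips occur only in special position.

We apply this to a very general Fano threefold $Y$ of Picard rank one with terminal quotient singularities, of any index and any codimension. A singular point of $Y$ is the centre of a link only if its Kawamata blow-up is weak Fano, and a smooth point only if $h^0(-K_Y)\ge 3$. In particular, a singular $Y$ is birationally superrigid as soon as $(-K_Y)^3\le \frac{1}{ra(r-a)}$ for each of its points $\frac1r(1,a,r-a)$. We also show that the list of Blanc and Lamy contains every link from $\p^3$ centred at a very general member of a component of the Hilbert scheme of smooth curves.
\end{abstract}

\maketitle

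\section{Introduction}

The blow-up of at most eight points of $\p^2$ carries a curve of positive canonical degree only when the points are in special position. In dimension three, such curves cause the main difficulty in the study of Sarkisov links. Every birational map from a Fano threefold $Y$ of Picard rank one to a Mori fibre space is a composition of links \cite{Cor95}, and the first link begins with an extremal blow-up $Z\to Y$. There are two possibilities:
\begin{enumerate}[$(i)$]
\item $Z$ is weak Fano, that is, $-K_Z$ is nef and big. This imposes the inequality $(-K_Z)^3>0$, which is easy to test.
\item $Z$ contains curves on which $K_Z$ is positive, and the link goes on with anti-flips. Then $(-K_Z)^3$ need not be positive.
\end{enumerate}

For blow-ups of smooth curves in $\p^3$, the first case was settled by J.~Blanc and S.~Lamy \cite{BL12}. The second case does occur: S.~Zikas \cite{Zik} classified it for curves on smooth cubic surfaces. It is also the case that one has to exclude in a proof of birational rigidity. Since the work of Iskovskikh and Manin \cite{IM}, this has been done one family at a time, using the equations of $Y$.

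We show that the second case is confined to special position, for a reason which does not involve equations. We work over $\C$. By a \emph{Fano orbifold} we mean a Fano threefold of Picard rank one with at most terminal quotient singularities. A family of Fano orbifolds over a smooth irreducible variety is \emph{complete} if its Kodaira--Spencer map is generically surjective. Every Fano orbifold belongs to a complete family. For any terminal threefold $X$ we put $\sigma(X)=\sum (r-1)$, the sum being over the points $\frac1r(1,a,r-a)$ of its basket.

\begin{theo}\label{thm:main}
Let $Y$ be a very general member of a complete family of Fano orbifolds, and let $Z\to Y$ be the first step of a Sarkisov link.
\begin{enumerate}[$(i)$]
\item If the centre of $Z\to Y$ is a singular point, of type $\frac1r(1,a,r-a)$, then $Z$ is weak Fano. In particular $(-K_Y)^3>\frac{1}{ra(r-a)}$.
\item If the centre is a smooth point, then
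$$h^0(-K_Y)\ge 3\qquad\text{and}\qquad 4h^0(-K_Y)+\sigma(Y)\ge 23.$$
\end{enumerate}
\end{theo}

Recall that $Y$ is \emph{birationally superrigid} if every birational map from $Y$ to a Mori fibre space is an isomorphism. We obtain a criterion which depends only on the degree and on the basket.

\begin{coro}\label{cor:rigid}
Let $Y$ be a very general member of a complete family of Fano orbifolds.
\begin{enumerate}[$(i)$]
\item Suppose that $Y$ is singular, and that $(-K_Y)^3\le\frac{1}{ra(r-a)}$ for each singular point $\frac1r(1,a,r-a)$ of $Y$. Then $Y$ is birationally superrigid.
\item Suppose that $(-K_Y)^3\le 1$ and $h^0(-K_Y)\le 2$. Then the Sarkisov links from $Y$ correspond bijectively to the singular points whose Kawamata blow-up is weak Fano with small anticanonical morphism. Thus $Y$ is birationally superrigid if and only if there is no such point.
\end{enumerate}
\end{coro}

Statements of this kind were known for particular families. The $95$ families of hypersurfaces of index one were treated by Corti, Pukhlikov and Reid \cite{CPR}, and without generality assumption by Cheltsov and Park \cite{CP}. For codimensions two, three and four we refer to \cite{Oka14}, \cite{AO} and \cite{Oka20}, and to the survey \cite{GO}. On the basis of these cases, T.~Okada \cite{Oka20} conjectured that a general quasi-smooth prime Fano threefold of codimension at least two is birationally superrigid if and only if it is singular and has no projection centre.

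The inequality in Corollary~\ref{cor:rigid}$(i)$ says that no Kawamata blow-up has positive anticanonical degree, which is the numerical obstruction to a projection. With this reading of the hypothesis, the corollary proves the ``if'' part of the conjecture in every codimension, for very general members. We do not prove the converse, except in the geometric form given in $(ii)$. Beyond codimension three no structure theorem for the equations is available, and the families are not classified.

For $\p^3$ we get the following. Here $\mathcal H_{g,d}$ is the Hilbert scheme of smooth connected space curves of genus $g$ and degree $d$.

\begin{theo}\label{thm:curves}
Let $\mathcal H\subset\mathcal H_{g,d}$ be an irreducible subvariety. Suppose that the blow-up of $\p^3$ along a very general $C\in\mathcal H$ is the first step of a Sarkisov link with $n$ anti-flips. Then $\dim\mathcal H\le 4d-n$.

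In particular, if $\mathcal H$ is an irreducible component of $\mathcal H_{g,d}$, then the blow-up is weak Fano and $(g,d)$ is one of the $34$ pairs in Table~{\rm\ref{tab:pairs}}.
\end{theo}

\begin{table}[ht]
$$\begin{array}{|l|l|}
\hline
\text{blow-up} & (g,d)\\
\hline
\text{Fano} & (0,1)\ (0,2)\ (0,3)\ (0,4)\ (1,3)\ (1,4)\\
 & (1,5)\ (2,5)\ (3,6)\ (4,6)\ (5,7)\ (10,9)\\
\hline
\text{with a flop} & (0,5)\ (0,6)\ (0,7)\ (1,6)\ (1,7)\ (2,6)\ (2,7)\ (2,8)\\
 & (3,7)\ (3,8)\ (4,7)\ (4,8)\ (5,8)\ (6,8)\ (6,9)\ (7,8)\\
 & (7,9)\ (8,9)\ (9,9)\ (10,10)\ (11,10)\ (14,11)\\
\hline
\end{array}$$
\caption{The pairs for which a very general curve in some component of $\mathcal H_{g,d}$ is the centre of a link. The existence of these links is proved in \cite{BL12}.}
\label{tab:pairs}
\end{table}

Both theorems come from a property of flips. For a projective terminal threefold $X$ we put
$$\G_X=(\Omega^1_X\otimes\omega_X)^{**},\qquad \delta(X)=\chi(X,\G_X).$$
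We think of $\delta(X)$ as the expected number of moduli: if $X$ has only quotient singularities, then $\delta(X)=-\chi(T_X)$.

\begin{theo}\label{thm:flips}
Let $X\dashrightarrow Z$ be a composition of $n$ flips of projective terminal threefolds, and assume that $Z$ has only quotient singularities. Put $\nu=\sigma(X)-\sigma(Z)$ and $\eta=\chi(-K_X)-\chi(-K_Z)$. Then
$$\delta(Z)-\delta(X)=\nu+\eta.$$
Moreover $\eta\ge0$ and $\nu\ge n$, and if $\eta>0$ then $\nu>n$.
\end{theo}

No assumption is made on the singularities of $X$ or of the intermediate models. The proof rests on the theorem of Koll\'ar and Mori on flips in families \cite{KM92}, on Mori's method of deforming the neighbourhood of a curve \cite{Mor}, and on Shokurov's difficulty \cite{Sho}. To pass from expected to actual numbers of moduli, we adapt a vanishing argument used by Namikawa \cite{Nam} and Sano \cite{San} for Fano threefolds. For Fano orbifolds with an anticanonical $K3$ surface, the number of moduli was expressed in terms of the basket by Brown and Fatighenti \cite{BF}.

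Section~\ref{sec:pre} collects the known results that we use. In Section~\ref{sec:moduli} we study the invariant $\delta$, and in Section~\ref{sec:flips} we prove Theorem~\ref{thm:flips}. The applications to Sarkisov links are in Section~\ref{sec:links}.

\section{Preliminaries}\label{sec:pre}

We write $X^\circ$ for the smooth locus of $X$, and $\omega_X^{[m]}=\Ol_X(mK_X)$. An isomorphism counts as a small morphism.

\subsection{Terminal singularities}\label{sec:terminal}

We refer to \cite{Rei}. A terminal threefold singularity is isolated. Analytically it is the quotient of a hypersurface germ by a cyclic group acting freely outside the origin, and each of its deformations is the quotient of an equivariant deformation of this hypersurface \cite[\S6]{KSB}. It has a \emph{$\Q$-smoothing}, that is, a one-parameter deformation whose general fibre has only quotient singularities $\frac1r(1,a,r-a)$. These form its \emph{basket}. Terminal quotient singularities are rigid \cite{Sch}.

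If $X$ is a terminal weak Fano threefold, then $\chi(-K_X)=h^0(-K_X)$ by Kawamata--Viehweg vanishing, and Reid's formula \cite[\S10]{Rei} reads
\begin{equation}\label{eq:reid}
(-K_X)^3=2h^0(-K_X)-6+\sum\frac{b(r-b)}{r}.
\end{equation}
The sum is over the basket, and $0<b<r$ is the inverse of $a$ modulo $r$. Each term lies between $\frac{r-1}{r}$ and $\frac{r-1}2$.

The \emph{difficulty} $\dif(X)$ is the number of exceptional divisors over $X$ of discrepancy less than $1$. These divisors appear on every resolution, so $\dif(X)$ is a sum of analytic invariants of the singular points. A quotient point of index $r$ has a resolution whose exceptional divisors have discrepancies $\frac1r,\dots,\frac{r-1}{r}$ \cite[5.7]{Rei}. Hence $\dif(X)=\sigma(X)$ if $X$ has only quotient singularities.

\subsection{Sarkisov links}\label{sec:sarkisov}

Let $Y$ be a Fano orbifold. A Sarkisov link from $Y$ begins with an extremal divisorial contraction $\varphi\colon Z\to Y$. It continues with the two-ray game on $Z$, played among $\Q$-factorial terminal threefolds, and it ends with a second Mori contraction, which is divisorial or of fibre type. By \cite{Cor95}, $Y$ is birationally superrigid if and only if there is no link from $Y$.

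The two Mori contractions give the two edges of the movable cone of $Z$, and the nef cones of the successive models subdivide this cone. Since both contractions are $K$-negative, the class $-K_Z$ lies in its interior. Let $X$ be the first model on which $-K$ is nef. Then $X$ is weak Fano with small anticanonical morphism, and the inverse of the first part of the link is a sequence of flips
\begin{equation}\label{eq:chain}
X=X_n\dashrightarrow X_{n-1}\dashrightarrow\dots\dashrightarrow X_0=Z.
\end{equation}
We say that the link has $n$ \emph{anti-flips}. Thus $n=0$ if and only if $Z$ is weak Fano. Conversely, if $Z$ is weak Fano with small anticanonical morphism, then $\varphi$ is the first step of a link, by the existence of flops and the minimal model program.

The following is well known.

\begin{prop}\label{pro:centres}
Let $\varphi\colon Z\to Y$ be the first step of a link from a Fano orbifold.
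\begin{enumerate}[$(i)$]
\item If the centre contains a singular point $\frac1r(1,a,r-a)$, then $\varphi$ is the Kawamata blow-up of this point, that is, the weighted blow-up with weights $\frac1r(1,a,r-a)$. We have $(-K_Z)^3=(-K_Y)^3-\frac1{ra(r-a)}$.
\item If the centre is a smooth point, then $\varphi$ is a weighted blow-up with weights $(1,a,b)$, where $a$ and $b$ are coprime.
\item If the centre is a curve, then $(-K_Y)^3>1$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertions $(i)$ and $(ii)$ are the theorems of Kawamata \cite{Kaw} and Kawakita \cite{Kwk}. For $(iii)$, the centre $\Gamma$ lies in $Y^\circ$ by $(i)$, so $-K_Y\cdot\Gamma\ge1$. Put $A=\varphi^*(-K_Y)$, and let $E$ be the exceptional divisor. Since $-K_Z=A-E$ is interior to the movable cone, $A-\mu E$ is movable for some $\mu>1$. Then $0\le A\cdot(A-\mu E)^2=(-K_Y)^3-\mu^2(-K_Y\cdot\Gamma)$.
\end{proof}

\subsection{A result of Koll\'ar and Mori}

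By a \emph{flip germ} we mean a pair of projective bimeromorphic morphisms
$$X\stackrel{f}{\longrightarrow}(\bar X,o)\stackrel{f^+}{\longleftarrow}X^+$$
onto a normal analytic germ, where $X$ and $X^+$ are terminal threefolds, the exceptional sets are non-empty curves lying over $o$, and $-K_X$ and $K_{X^+}$ are relatively ample. The curves may be reducible, and nothing is assumed $\Q$-factorial. We denote by $\DD$ a small disc with coordinate $t$.

\begin{prop}[{\cite[11.7]{KM92}}]\label{pro:KM}
Consider a flip germ, and let $\mathcal X\to\DD$ be a flat deformation of the germ of $X$ along $f^{-1}(o)$. Then $f$ extends to a contraction $F\colon\mathcal X\to\bar{\mathcal X}$ over $\DD$. The flip $F^+\colon\mathcal X^+\to\bar{\mathcal X}$ of $F$ exists, and it commutes with base change. In particular $\mathcal X^+\to\DD$ is a deformation of $X^+$.
\end{prop}

\subsection{Very general members}

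\begin{lemm}\label{lem:spread}
Let $Y$ be a very general member of a flat projective family of threefolds with terminal quotient singularities, over a smooth irreducible variety $B$. Let $\kappa$ be the rank of the Kodaira--Spencer map at $Y$. Let $Y\dashrightarrow X$ be a birational map to a normal projective threefold which contracts no divisor. Then
$$h^1(X^\circ,T_X)\ge\kappa\qquad\text{and}\qquad h^0(X^\circ,T_X)\le h^0(Y,T_Y).$$
\end{lemm}

\begin{proof}
The map identifies an open set $U\subset Y^\circ$, whose complement in $Y$ has codimension at least two, with an open set of $X^\circ$. As $T_Y$ is reflexive, the restriction $H^i(Y,T_Y)\to H^i(U,T_U)$ is bijective for $i=0$ and injective for $i=1$. This gives the second inequality.

The family is defined over a countable algebraically closed field $k\subset\C$, and we take for $Y$ the fibre over a point $b\in B(\C)$ lying on no proper subvariety defined over $k$. The varieties $X$, $U$ and the two open immersions of $U$ are defined over a finitely generated extension of $k(b)$. So they form the fibre, over a point $b'$ lying above $b$, of a family of such data over a variety $B'$ which is smooth over $B$. After shrinking $B'$, the family of the $X^\circ$ is smooth. Any $\xi\in T_bB$ lifts to some $\xi'\in T_{b'}B'$. The Kodaira--Spencer classes of $\xi$ in $H^1(Y,T_Y)$ and of $\xi'$ in $H^1(X^\circ,T_X)$ have the same restriction to $U$. The first inequality follows.
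\end{proof}

\section{The number of moduli}\label{sec:moduli}

Let $X$ be a projective terminal threefold. The sheaf $\omega_X$ has depth $3$ at each singular point, so for $i\le1$ the group $\mathrm{Ext}^i(\G_X,\omega_X)$ does not change upon restriction to $X^\circ$. By Serre duality,
\begin{equation}\label{eq:dual}
h^3(X,\G_X)=h^0(X^\circ,T_X),\qquad h^2(X,\G_X)=h^1(X^\circ,T_X).
\end{equation}
If $X$ has only quotient singularities, then $\G_X$ is Cohen--Macaulay and $h^i(\G_X)=h^{3-i}(T_X)$ for all $i$. In this case $\delta(X)=-\chi(T_X)$.

\subsection{A vanishing theorem}

\begin{prop}\label{pro:vanishing}
Let $X$ be a terminal weak Fano threefold with small anticanonical morphism. Then $H^0(X,\G_X)=H^1(X,\G_X)=0$, and therefore
$$\delta(X)=h^1(X^\circ,T_X)-h^0(X^\circ,T_X).$$
\end{prop}

\begin{proof}
Let $X\to V$ be the anticanonical morphism. For $m$ large and divisible, a general $D_0\in\lvert-mK_X\rvert$ is smooth, and it avoids the singular points and the contracted curves. Let
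$$p\colon X'=\mathrm{Spec}_X\bigoplus_{i=0}^{m-1}\omega_X^{[i]}\longrightarrow X$$
be the cyclic cover branched along $D_0$, and let $D\subset X'$ be the reduced preimage of $D_0$. Then $X'$ is terminal, it is smooth along $D$, and $\Ol(-D)\simeq p^*\omega_X$ over $X^\circ$. Put $\Omega=(\Omega^1_{X'})^{**}$. Over $X^\circ$ the sheaf $\Omega^1_X$ is a direct summand of $p_*\Omega$. Hence, by reflexivity, $\G_X$ is a direct summand of $p_*(\Omega(-D))$.

So we have to show that $H^i(X',\Omega)\to H^i(D,\Omega|_D)$ is bijective for $i=0$ and injective for $i=1$. The kernel $\Ol_D(-D)$ of $\Omega|_D\to\Omega^1_D$ has no section. It is therefore enough to prove the same assertions for
\begin{equation}\label{eq:restr}
H^i(X',\Omega)\longrightarrow H^i(D,\Omega^1_D).
\end{equation}

Let $X'\to V'\to V$ be the Stein factorisation. The morphism $X'\to V'$ is small, and it is an isomorphism near $D$, which is ample on $V'$. Let $\Sigma\subset V'$ be the finite set formed by the images of the singular points and of the contracted curves. Then $U=V'\smallsetminus\Sigma$ is also a smooth open subset of $X'$. The affine threefold $V'\smallsetminus D$ has no homology in degree greater than $3$ \cite{Ham}. By Lefschetz duality, with complex coefficients,
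$$H^i(U,D)\simeq H_{6-i}(V'\smallsetminus D,\Sigma)=0\qquad\text{for } i\le 2.$$
So $H^1(U)\to H^1(D)$ is bijective and $H^2(U)\to H^2(D)$ is injective.

Let $\pi\colon W\to X'$ be a projective resolution which is an isomorphism over the smooth locus, with exceptional prime divisors $E_j$. These are the only divisors in $W\smallsetminus U$, so there is an exact sequence
$$0\to H^1(W)\to H^1(U)\to\bigoplus\C E_j\to H^2(W)\to H^2(U).$$
By the negativity lemma, a non-zero linear combination of the $E_j$ has non-zero degree on some curve contracted by $\pi$. It follows that $H^1(W)\to H^1(D)$ is bijective. It also follows that a class in $H^2(W)$ is zero if it vanishes on $D$ and on all the curves contracted by $\pi$.

Finally we have $\Omega=\pi_*\Omega^1_W$, by the extension theorem for differential forms \cite{GKKP}. Hence $H^0(X',\Omega)=H^{1,0}(W)$, and \eqref{eq:restr} is bijective for $i=0$. By the Leray spectral sequence, $H^1(X',\Omega)$ is the kernel of $H^{1,1}(W)\to H^0(R^1\pi_*\Omega^1_W)$. Its elements have degree zero on the curves contracted by $\pi$, so \eqref{eq:restr} is injective for $i=1$. The formula for $\delta(X)$ now follows from \eqref{eq:dual}.
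\end{proof}

In particular a Fano orbifold satisfies $H^2(T_Y)=0$. Its deformations are thus unobstructed, and the Hilbert scheme of a pluri-anticanonical embedding provides a complete family containing it.

\subsection{A Riemann--Roch formula}

\begin{lemm}\label{lem:kawamata}
Let $Y$ be a projective threefold with terminal quotient singularities, and let $\varphi\colon Z\to Y$ be the Kawamata blow-up of a singular point. Then $\delta(Z)=\delta(Y)$ and $\chi(-K_Z)=\chi(-K_Y)$.
\end{lemm}

\begin{proof}
We show that $R\varphi_*T_Z=T_Y$ and $R\varphi_*\omega_Z^{[-1]}=\omega_Y^{[-1]}$. This is a local question, so we may take $Y=\frac1r(1,a,r-a)$. Then $Z$ is the quotient of $\C\times(\C^3\smallsetminus0)$ by $\C^*$, acting on the coordinates $u,x_1,x_2,x_3$ with weights $-r,1,a,r-a$.

The group $H^i(Z,\Ol(k))$ is the part of weight $k$ of $H^i(\C\times(\C^3\smallsetminus0),\Ol)$. The latter group is zero for $i\neq0,2$, and for $i=2$ all its weights are at most $-r-1$. So $\Ol(k)$ has no higher cohomology for $k\ge-r$. The same is then true of $\omega_Z^{[-1]}=\Ol(1)$, and of $T_Z$, by the Euler sequence
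$$0\to\Ol\to\Ol(-r)\oplus\Ol(1)\oplus\Ol(a)\oplus\Ol(r-a)\to T_Z\to0.$$

Let $0<w<r$. A monomial $M$ in the $x_i$ whose weight is congruent to $w$ modulo $r$ has weight $w+rk$ with $k\ge0$, and then $u^kM$ has weight $w$. Taking $w=1$, we see that every section of $\omega_Y^{[-1]}$ lifts to $Z$. Taking for $w$ the weight of $x_i$, we see that every invariant vector field $M\partial/\partial x_i$ lifts to $Z$.
\end{proof}

We denote by $e(X)$ the Euler characteristic of the intersection cohomology of $X$. It is the usual Euler number if $X$ has only quotient singularities.

\begin{prop}\label{pro:RR}
One can attach to each analytic type of terminal threefold singularity $P$ a number $c(P)$ in such a way that every projective terminal threefold $X$ satisfies
$$\delta(X)+\chi(-K_X)=22\chi(\Ol_X)-\tfrac12e(X)-c(X),\quad\text{where } c(X)=\sum_{P\in\mathrm{Sing}\,X}c(P).$$
For a quotient point of index $r$ we have $c(P)=r-1$.
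\end{prop}

\begin{proof}
If $X$ is smooth, the formula follows from
$$\chi(T_X)=\tfrac12c_1^3-19\chi(\Ol_X)+\tfrac12c_3,\qquad\chi(-K_X)=\tfrac12c_1^3+3\chi(\Ol_X).$$
In general, let $\pi\colon W\to X$ be the canonical resolution. Over a singular point it depends only on the analytic germ. Put $\F=\G\oplus\omega^{[-1]}$. Then $\chi(\F_X)-\chi(\F_W)$ is an alternating sum of the lengths of $\F_X/\pi_*\F_W$ and of the $R^i\pi_*\F_W$, $i>0$. So it is a sum of contributions of the singular points, each depending only on the germ. The same holds for $e(X)-e(W)$, and $\chi(\Ol_X)=\chi(\Ol_W)$. This proves the formula.

Now apply it to both sides of the Kawamata blow-up $Z\to Y$ of a point $P$ of type $\frac1r(1,a,r-a)$. The exceptional divisor is $\p(1,a,r-a)$, so $e(Z)=e(Y)+2$. Along this divisor $Z$ is smooth, except for two quotient points $P'$ and $P''$ of indices $a$ and $r-a$; a point of index $1$ is smooth and has $c=0$. Lemma~\ref{lem:kawamata} gives $c(P)=1+c(P')+c(P'')$, whence $c(P)=r-1$ by induction.
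\end{proof}

\begin{rem}
For a Fano orbifold, Propositions~\ref{pro:vanishing} and~\ref{pro:RR} give
$$h^1(T_Y)-h^0(T_Y)=20+h^{2,1}(Y)-h^0(-K_Y)-\sigma(Y).$$
This is the count of \cite{BF}, without the assumption that $\lvert-K_Y\rvert$ contains a $K3$ surface. For $Y_{12,14}\subset\p(2,3,4,5,6,7)$ we have $h^{2,1}=18$, $h^0(-K_Y)=0$ and $\sigma=15$, and we recover the value $23$ found there by computer.
\end{rem}

\section{Flips}\label{sec:flips}

\begin{setup}\label{setup:flip}
Let $\F$ stand for one of the sheaves $\G$ or $\omega^{[-m]}$, $m\ge1$. For a flip germ $X\to\bar X\leftarrow X^+$ we put
$$\Delta_\F=\length R^1f_*\F_X-\length R^1f^+_*\F_{X^+}.$$
We have $f_*\F_X=f^+_*\F_{X^+}$, since the sheaves are reflexive and the morphisms are small. So for a flip of projective threefolds, $\chi(\F_{X^+})-\chi(\F_X)$ is the sum of the numbers $\Delta_\F$ of its germs.

By Kawamata--Viehweg vanishing $R^1f_*\omega_X^{[-m]}=0$. We put
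$$\eta(f)=-\Delta_{\omega^{[-1]}}=\length R^1f^+_*\omega_{X^+}^{[-1]}\ \ge0.$$
For a germ, the invariants $c$ and $\dif$ refer to the singular points lying over $o$.
\end{setup}

\subsection{A single flip}

\begin{prop}\label{pro:single}
Every flip germ satisfies the following:
\begin{enumerate}[$(i)$]
\item $\Delta_\G=\eta(f)+c(X)-c(X^+)$;
\item $\dif(X)-\dif(X^+)\ge1$, and the inequality is strict if $\eta(f)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
The singularity $(\bar X,o)$ is isolated, hence algebraic \cite[Theorem 3.8]{Art}. So we may assume that $\bar X$ is a projective threefold, smooth away from $o$. For $m$ large and divisible, $X$ and $X^+$ are the blow-ups of the sheaves $\omega_{\bar X}^{[-m]}$ and $\omega_{\bar X}^{[m]}$. They are thus projective too.

$(i)$ Let $IC_X$ be the intersection complex, with cohomology sheaves in degrees $0,1,2$. Those in degrees $1$ and $2$ have finite support, so the hypercohomology of $IC_X$ on the curve $f^{-1}(o)$ vanishes in degrees $\ge3$. As $Rf_*IC_X$ is self-dual, it is equal to $IC_{\bar X}$. The same holds for $f^+$, so $e(X)=e(X^+)$. We also have $\chi(\Ol_X)=\chi(\Ol_{X^+})$, and Proposition~\ref{pro:RR} gives the result.

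$(ii)$ We replace $\bar X$ by an affine neighbourhood of $o$. Take $m>2$ such that $\lvert-mK_X\rvert$ is free. Let $\mathcal M$ be its strict transform on $X^+$, and let $M\in\mathcal M$ be general. For every divisor $E$ over $X$, the discrepancies satisfy
\begin{equation}\label{eq:disc}
a(E,X)=a(E,X^+)-\tfrac1m\mult_E\mathcal M.
\end{equation}
So the divisors counted by $\dif(X^+)$ are also counted by $\dif(X)$.

Let $\Gamma$ be an irreducible curve contracted by $f^+$. Let $E_1$ be the divisor obtained by blowing up its generic point, and put $m_1=\frac1m\mult_\Gamma\mathcal M$. We have $a(E_1,X^+)=1$ and $a(E_1,X)=1-m_1$. Here $m_1>0$ because $M\cdot\Gamma<0$, and $m_1<1$ because $X$ is terminal. So $E_1$ is counted by $\dif(X)$ and not by $\dif(X^+)$, which proves the inequality.

Assume now that $\dif(X)-\dif(X^+)=1$. We claim that the pair $(X^+,\frac2mM)$ is klt at the generic point of $\Gamma$. Recall that a boundary on a smooth surface germ is klt if its coefficients are less than $1$ and its multiplicity is at most $1$. Suppose that the claim fails. Then $2m_1>1$, and on the blow-up of $\Gamma$ the crepant boundary is
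$$\tfrac2mM'+(2m_1-1)E_1,$$
where $M'$ is the strict transform of $M$. Its coefficients lie between $0$ and $1$, so it fails to be klt along some curve $\Gamma'\subset E_1$ which dominates $\Gamma$. By Bertini's theorem, $\Gamma'$ is a base curve of the strict transform $\mathcal M'$ of $\mathcal M$. Putting $m_2=\frac1m\mult_{\Gamma'}\mathcal M'$, we get $2m_2+2m_1-1>1$. Let $E_2$ be the divisor obtained by blowing up $\Gamma'$. Then $a(E_2,X^+)=2$, whereas $a(E_2,X)=2-m_1-m_2<1$ by \eqref{eq:disc}. So the difficulty drops by at least two, a contradiction.

The pair $(X^+,\frac2mM)$ is therefore klt outside a finite set. Let $\pi\colon W\to X^+$ be a log resolution of it, and put
$$\mathcal J=\pi_*\Ol_W\big(K_W+\lceil\pi^*(-2K_{X^+}-\tfrac2mM)\rceil\big).$$
This is a subsheaf of $\omega_{X^+}^{[-1]}$, and the two sheaves agree wherever $X^+$ is smooth and the pair is klt. So the quotient has finite length. Since $-2K_{X^+}-\frac2mM\sim_\Q0$, Kawamata--Viehweg vanishing for the birational morphisms $\pi$ and $f^+\circ\pi$ gives $R^1f^+_*\mathcal J=0$. Hence $\eta(f)=0$.
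\end{proof}

Nothing is claimed about the numbers $c(P)$ at non-quotient points. We shall remove these points by a deformation.

\subsection{Flips in a family}

\begin{lemm}\label{lem:constant}
In the situation of Proposition~{\rm\ref{pro:KM}}, for small $t$ the diagram $X_t\to\bar X_t\leftarrow X_t^+$ consists of a finite non-empty set of flip germs. The sum of their numbers $\Delta_\F$ does not depend on $t$.
\end{lemm}

\begin{proof}
The locus in $\bar{\mathcal X}$ over which $F$ or $F^+$ is not an isomorphism meets the central fibre only at $o$. After shrinking, it is finite over $\DD$, the fibres of $F$ and $F^+$ have dimension at most one, and $X_t$ and $X^+_t$ are terminal. If one of $f_t$, $f_t^+$ is an isomorphism over a point, then $K_{\bar X_t}$ is $\Q$-Cartier at this point, and the other one is an isomorphism too. So the diagram consists of finitely many flip germs.

Locally $\mathcal X$ is the quotient of a family $\mathcal V\to\DD$ of hypersurfaces with isolated singularities by a cyclic group, whose action on each fibre is free outside a finite set. The sheaf $\Omega^1_{\mathcal V/\DD}$ is the cokernel of a map $\Ol\to\Ol^4$ which is injective on each fibre. So it is flat over $\DD$, and its restrictions to the fibres have depth at least two, hence are reflexive. Taking invariants in $\Omega^1_{\mathcal V/\DD}\otimes\omega_{\mathcal V/\DD}$ or in $\omega_{\mathcal V/\DD}^{-m}$, we get a reflexive sheaf $\F_{\mathcal X}$, flat over $\DD$, whose restriction to each $X_t$ is $\F_{X_t}$. We define $\F_{\mathcal X^+}$ in the same way. Since $F$ and $F^+$ are small, these two sheaves have the same direct image $\mathcal A$ on $\bar{\mathcal X}$.

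The sheaves $\mathcal R=R^1F_*\F_{\mathcal X}$ and $\mathcal R^+=R^1F^+_*\F_{\mathcal X^+}$ are finite over $\DD$. For $s\in\DD$ we have an exact sequence
$$\mathcal A\to f_{s*}\F_{X_s}\to\mathcal R\xrightarrow{\,t-s\,}\mathcal R\to R^1f_{s*}\F_{X_s}\to0.$$
Hence
$$\length R^1f_{s*}\F_{X_s}=\rank_{\Ol_\DD}\mathcal R+\length\mathrm{coker}(\mathcal A\to f_{s*}\F_{X_s}).$$
The same formula holds for $X_s^+$, with the same cokernel. So the sum of the $\Delta_\F$ is equal to $\rank\mathcal R-\rank\mathcal R^+$ for every $s$.

Finally, for $m$ large and divisible, $R^1f^+_*\omega_{X^+}^{[-m]}$ surjects onto $H^1(\Gamma,\omega_{X^+}^{[-m]}|_\Gamma)\neq0$, where $\Gamma$ is a curve contracted by $f^+$. So $\Delta_{\omega^{[-m]}}<0$, and the set of flip germs is non-empty for every $t$.
\end{proof}

The curves modified by a sequence of flips need not be simultaneously contractible, so we deform a neighbourhood of their union. The gluing below is that of \cite[\S1b]{Mor}.

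\begin{lemm}\label{lem:glue}
Let $X$ be a terminal threefold, and let $\Gamma\subset X$ be a compact analytic subset of dimension at most one. Then a neighbourhood of $\Gamma$ has a flat deformation $\mathcal N\to\DD$ which is a $\Q$-smoothing near each singular point of $X$ on $\Gamma$.
\end{lemm}

\begin{proof}
Let $P\in\Gamma$ be a singular point of $X$, and let $\mathcal V\to\DD$ be a $\Q$-smoothing of $(X,P)$, with $\mathcal V$ Stein. The locus where this map is not smooth meets the central fibre only at $P$. Choose a function $h$ on $\mathcal V$ which vanishes on this locus, but on no branch of $\Gamma$ at $P$. If $B_1\Subset B_2$ are small open balls around $P$, the compact set $K=\Gamma\cap(\overline{B}_2\smallsetminus B_1)$ lies in the Stein manifold $\{h\neq0\}$. There $\partial/\partial t$ lifts to a holomorphic vector field, whose flow trivialises the family near $K$.

We use this trivialisation to glue a neighbourhood of $\Gamma\cap B_2$ in $\mathcal V$ to the trivial deformation of a neighbourhood of $\Gamma\smallsetminus\overline{B}_1$. Doing so at every singular point gives $\mathcal N$, as a germ along $\Gamma$.
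\end{proof}

\subsection{Proof of Theorem~\ref{thm:flips}}

We number the models as in \eqref{eq:chain}. There are closed subsets $\Gamma_i\subset X_i$ of dimension at most one, containing the flipping and the flipped curves of $X_i$, such that the flips identify the open sets $X_i\smallsetminus\Gamma_i$ with each other. The singular points of this common open set contribute equally to $\sigma(X)$ and to $\sigma(Z)$.

Let $\mathcal N_n\to\DD$ be the deformation of a neighbourhood of $\Gamma_n$ given by Lemma~\ref{lem:glue}. We apply Proposition~\ref{pro:KM} near each connected component of the flipping locus of $X_n$, and we leave $\mathcal N_n$ unchanged elsewhere. This produces a deformation $\mathcal N_{n-1}$ of a neighbourhood of $\Gamma_{n-1}$. Repeating the process, we obtain deformations $\mathcal N_i\to\DD$ of neighbourhoods of all the $\Gamma_i$. We shrink them so that the locus where $\mathcal N_i\to\DD$ is not smooth is finite over $\DD$, and meets the central fibre inside $\Gamma_i$.

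Fix a small $t\ne0$, and let $N_i$ be the fibre of $\mathcal N_i$ over $t$. The singularities of $N_n$ are the baskets of the points of $X$ on $\Gamma_n$. By rigidity, the singularities of $N_0$ are those of $Z$ on $\Gamma_0$. Thus $N_n$ and $N_0$ have only quotient singularities, for which $c$, $\dif$ and $\sigma$ coincide. We get
\begin{equation}\label{eq:nu}
\nu=c(N_n)-c(N_0)=\dif(N_n)-\dif(N_0).
\end{equation}

Let $\Phi$ be the set of all flip germs which occur in the maps $N_i\dashrightarrow N_{i-1}$. By Lemma~\ref{lem:constant}, it has at least $n$ elements, and
$$\delta(Z)-\delta(X)=\sum_{f\in\Phi}\Delta_\G(f),\qquad\eta=\sum_{f\in\Phi}\eta(f)\ge0.$$
We now sum the assertions of Proposition~\ref{pro:single} over $\Phi$. The contributions of the intermediate $N_i$ cancel. By \eqref{eq:nu}, assertion $(i)$ gives $\delta(Z)-\delta(X)=\eta+\nu$. Assertion $(ii)$ gives $\nu\ge n$, with strict inequality if some $\eta(f)$ is positive.\hfill$\square$

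\section{Sarkisov links}\label{sec:links}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $X$ and $n$ be as in \S\ref{sec:sarkisov}. By Proposition~\ref{pro:centres}, the threefold $Z$ has only quotient singularities, so Theorem~\ref{thm:flips} applies to $X\dashrightarrow Z$. The map $Y\dashrightarrow X$ contracts no divisor, and the family is complete. So Lemma~\ref{lem:spread}, together with Proposition~\ref{pro:vanishing} for $X$ and for $Y$, gives
\begin{equation}\label{eq:key}
\delta(X)\ge h^1(T_Y)-h^0(T_Y)=\delta(Y).
\end{equation}

Suppose first that the centre is a singular point. By Lemma~\ref{lem:kawamata} and Theorem~\ref{thm:flips} we have $\delta(Y)=\delta(Z)\ge\delta(X)+n$. Hence $n=0$, that is, $Z$ is weak Fano. This proves $(i)$.

Suppose now that $\varphi\colon Z\to Y$ is the blow-up of a smooth point with weights $(1,a,b)$. It creates quotient points of indices $a$ and $b$, so
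$$\sigma(Z)=\sigma(Y)+a+b-2,\qquad e(Z)=e(Y)+2.$$
By Proposition~\ref{pro:RR}, the quantity $\delta+\chi(-K)$ drops by $a+b-1$ from $Y$ to $Z$. By Theorem~\ref{thm:flips}, it drops by $\nu$ from $Z$ to $X$. Put $k=h^0(-K_Y)-h^0(-K_X)$. Then \eqref{eq:key} becomes
\begin{equation}\label{eq:k}
k\ge a+b-1+\nu.
\end{equation}

We claim that $k\ge3$. If $\eta>0$, then $\nu>n\ge1$, and the claim follows from \eqref{eq:k}. If $\eta=0$, then $k=\chi(-K_Y)-\chi(-K_Z)$. The discrepancy of $\varphi$ is $a+b$, so $\varphi_*\omega_Z^{[-1]}=I\cdot\omega_Y^{[-1]}$, where $I$ is the ideal of functions of weight at least $a+b$. The higher direct images are zero by Kawamata--Viehweg vanishing, so $k$ is the colength of $I$. Since $I$ is contained in the square of the maximal ideal, we get $k\ge4$. This proves the claim, and so $h^0(-K_Y)\ge3$.

Finally, \eqref{eq:k} gives $\sigma(X)=\sigma(Z)+\nu\le\sigma(Y)+k-1$. By \eqref{eq:reid},
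$$0<(-K_X)^3\le 2\big(h^0(-K_Y)-k\big)-6+\tfrac12\big(\sigma(Y)+k-1\big).$$
Hence $4h^0(-K_Y)+\sigma(Y)>3k+13\ge22$.\hfill$\square$

\subsection{Proof of Corollary~\ref{cor:rigid}}

$(i)$ No link is centred at a singular point, by Theorem~\ref{thm:main}$(i)$. As $Y$ is singular, the hypothesis gives $(-K_Y)^3\le\frac12$, so no link is centred at a curve, by Proposition~\ref{pro:centres}$(iii)$. The sum in \eqref{eq:reid} is at least $\frac12$, with equality only if $Y$ has a single singular point, of index $2$. So either $h^0(-K_Y)\le2$, or $h^0(-K_Y)=3$ and $\sigma(Y)=1$. In both cases Theorem~\ref{thm:main}$(ii)$ excludes the smooth points. There is thus no link from $Y$.

$(ii)$ Curves are excluded by Proposition~\ref{pro:centres}$(iii)$, and smooth points by Theorem~\ref{thm:main}$(ii)$. A link centred at a singular point is determined by this point, and it has no anti-flip by Theorem~\ref{thm:main}$(i)$. The converse was recalled in \S\ref{sec:sarkisov}.\hfill$\square$

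\begin{exple}
Consider a complete family of Fano orbifolds of degree $\frac1{42}$, with basket
$$\tfrac12(1,1,1),\quad\tfrac13(1,1,2),\quad\tfrac15(1,1,4),\quad\tfrac15(1,2,3),\quad\tfrac17(1,1,6).$$
The numbers $ra(r-a)$ are $2,6,20,30,42$, so a very general member is birationally superrigid. For the Pfaffian threefolds in $\p(1,5,6,7,8,9,10)$, which have these invariants, this is proved in \cite{AO} by a separate study of the equations at each point.
\end{exple}

\begin{rem}
Theorem~\ref{thm:main}$(ii)$ applies to all $95$ families of \cite{CPR}. Indeed, the nine families with $h^0(-K_Y)\ge3$ satisfy $4h^0(-K_Y)+\sigma(Y)\le20$, the maximum being attained by the quartic. For very general members, this excludes the smooth points without the $4n^2$-inequality.
\end{rem}

\subsection{Proof of Theorem~\ref{thm:curves}}

We may assume that $\mathcal H$ is smooth. Let $\varphi\colon Z\to\p^3$ be the blow-up of $C$, and let $N_C$ be the normal bundle of $C$. The higher direct images of $T_Z$ vanish, and there is an exact sequence
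$$0\to\varphi_*T_Z\to T_{\p^3}\to N_C\to0.$$
Thus $\delta(Z)=\chi(N_C)-15=4d-15$.

The Kodaira--Spencer map of the family of blow-ups over $\mathcal H$ is the restriction to $T_C\mathcal H\subset H^0(N_C)$ of the connecting map $H^0(N_C)\to H^1(T_Z)$. The kernel of the connecting map has dimension $15-h^0(T_Z)$. So the Kodaira--Spencer map has rank at least $\dim\mathcal H-15+h^0(T_Z)$.

Let $X$ be as in \S\ref{sec:sarkisov}. We apply Lemma~\ref{lem:spread} to $Z\dashrightarrow X$. Together with Proposition~\ref{pro:vanishing} and Theorem~\ref{thm:flips}, it gives
$$\dim\mathcal H-15\le\delta(X)=4d-15-\nu-\eta\le4d-15-n.$$

Every irreducible component of $\mathcal H_{g,d}$ has dimension at least $4d$. For a component we thus get $n=0$, so $Z$ is weak Fano with small anticanonical morphism. By \cite[Theorem 1.1]{BL12}, a weak Fano blow-up has $(g,d)$ in Table~\ref{tab:pairs}, or equal to one of $(3,4)$, $(6,7)$, $(9,8)$, $(12,10)$, $(19,12)$. For these five pairs the anticanonical morphism contracts a divisor \cite[\S5.3]{BL12}.\hfill$\square$

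\begin{rem}
Curves of positive canonical degree can persist along a whole component of the Hilbert scheme. For instance, every curve of genus $15$ and degree $11$ has a $5$-secant line \cite[\S4]{BL12}. Theorem~\ref{thm:curves} shows that a very general curve in such a component is never the centre of a link.
\end{rem}

\end{document}
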